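\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\B}{\mathrm B}

\begin{document}

\title[Smooth stacks without the resolution property]{Smooth stacks with affine diagonal and without the resolution property}
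\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a question of Totaro by constructing, over any field, a smooth algebraic stack with affine diagonal that does not have the resolution property.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

An algebraic stack has the \emph{resolution property} when each of its coherent sheaves is a quotient of a vector bundle. This property allows one to compute with vector bundles in $K$-theory and in intersection theory, and it also has a geometric meaning. By Thomason \cite{Thomason}, it holds for the quotient of a quasi-affine scheme by $\GL_n$. By Totaro \cite{Totaro} in the normal case, and Gross \cite{Gross} in general, these quotients are the only examples with affine stabilizers. In particular, for such stacks, an affine diagonal is a necessary condition. Totaro asked to what extent it is sufficient \cite{Totaro}. This article deals with the smooth case of his problem:

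\begin{question}\label{q:main}
Let $\cX$ be a smooth algebraic stack of finite type over a field, with affine diagonal. Does $\cX$ have the resolution property?
\end{question}

There are good reasons to expect a ``yes''. This is the answer for schemes, see \cite{Totaro}. By the work of Kresch and Vistoli \cite{KV}, it is also the answer, in characteristic $0$, for separated Deligne--Mumford stacks with quasi-projective coarse space. Moreover, Alper, Hall and Rydh \cite{AHR1} have shown that $\cX$ is \'etale-locally the quotient of an affine scheme near any point with linearly reductive stabilizer. When $\cX$ has a good moduli space, this even holds locally for the Nisnevich topology of that space \cite{AHR2}.

The classical stacks with affine diagonal and too few vector bundles are singular. One is a $\Gm$-gerbe of infinite order over a normal affine surface \cite{EHKV}. Another is the classifying stack of a torus with infinite monodromy over a nodal curve \cite[Exp.~X]{SGA3}. Neither mechanism survives over a regular base, where $\Gm$-gerbes have finite order and tori have finite monodromy. The closest earlier example known to us is due to Kresch \cite{Kresch}: the stack of prestable curves of genus $0$ with at most two nodes is smooth, and it is not a quotient stack. Its diagonal, however, is not affine.\footnote{The family of conics $xy=ab\,z^2$ and a small resolution of its total space are isomorphic away from $a=b=0$, and the isomorphism does not extend.}

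Our construction has an analogue in foliation theory. Fischer and Laurent-Gengoux \cite{FL} describe the formal neighborhood of a leaf $L$ of a singular foliation by means of a transverse model, which is constant along $L$, and of an \emph{outer holonomy}, which is a morphism from $\pi_1(L)$ to the outer symmetries of this model. They rebuild the foliation from the corresponding Galois cover and a principal bundle, by gluing. They also point out that the outcome may not be obtainable from the action of a finite-dimensional group \cite[\S 2.2 and \S 3]{FL}. Now, being obtainable from a group action is precisely what Question~\ref{q:main} is about.

We borrow their terminology, and likewise glue by an outer symmetry. We start from a linear quotient $[V/G]$ and an invariant function $d$. The fibers of $d$ over non-zero values are all alike and serve as a transverse model, while a curve $L$ of such values takes the place of the leaf. We twist this family by an outer holonomy of order two, and leave the fiber over $0$ untouched. The two models we use are the following:

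\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Name & Quadruples & Cubes\\ \hline
Group $G$ & $\SL_2\times\Gm$ & $\SL_2\times\SL_2\times\SL_2$\\ \hline
Representation $V$ & $(k^2)^4$ & $k^2\otimes k^2\otimes k^2$\\ \hline
Function $d$ & $\det(v_1,v_2)+\det(v_3,v_4)$ & hyperdeterminant\\ \hline
General fiber & $[\text{affine quadric}/\Gm]$ & $\B\Gm^2$\\ \hline
Outer symmetry & a reflection of the quadric & an involution in $\GL_2(\mathbb Z)$\\ \hline
\end{tabular}
\end{center}

A finite holonomy looks harmless, since one can usually average over it. But a vector bundle also has to extend over the fiber at $0$, where it gives a representation of $G$. The sum of the squares of its weights is then confined to a certain cone, and the interior of this cone need not contain any element compatible with the holonomy.

As a result, the answer to Question \ref{q:main} is ``no'', over every field (see Theorem \ref{thm:main}). One may try to save the statement by adding assumptions:
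\begin{enumerate}
\item[Q2] What if $\cX$ has a dense open subscheme? For smooth Deligne--Mumford stacks, this forces $\cX$ to be a quotient stack \cite{EHKV}.
\item[Q3] \textbf{a}: If $\cX$ has a good moduli space, does the resolution property hold at least Zariski-locally?

\noindent \textbf{b}: If it holds Zariski-locally on a projective good moduli space, does it hold globally?
\end{enumerate}
The answers remain negative. More precisely, we obtain smooth stacks with affine diagonal with the following features:
\begin{enumerate}
\item Over any field, one of dimension $4$ with a dense open subscheme, and with a point no open neighborhood of which has the resolution property or is a quotient stack (see Theorem \ref{thm:main}). Its Grothendieck group is not generated by vector bundles (see Corollary \ref{cor:K}).
\item In characteristic $0$, one whose good moduli space is a smooth affine curve, whose stabilizers all have positive dimension, and whose vector bundles are all trivial. It belongs to a family in which we determine exactly when the resolution property holds (see Theorem \ref{thm:cubes}).
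\item In characteristic $0$, one which is a union of two linear quotients, has good moduli space $\mathbb P^1$, and has no vector bundles other than those of $\mathbb P^1$ (see Proposition \ref{prop:P1}).
\item Over $\mathbb C$, one which is isomorphic to its good moduli space away from a single point of the latter, and is still not a quotient stack (see Proposition \ref{prop:node}).
\end{enumerate}
All these examples have a stabilizer containing $\SL_2$. We prove nothing about Totaro's problem for stacks with quasi-finite stabilizers.

\medskip
\noindent\textbf{Conventions:}

\noindent$\bullet$ Schemes and stacks are of finite type over a field $k$. A \emph{quotient stack} is a stack $[Y/\GL_n]$ with $Y$ an algebraic space. It carries a vector bundle on whose fibers all stabilizers act faithfully.

\noindent$\bullet$ A \emph{good moduli space} is a morphism $\phi\colon\cX\to Y$ to an algebraic space such that $\phi_*$ is exact on quasi-coherent sheaves and $\phi_*\cO_\cX=\cO_Y$. For $k$ algebraically closed, the fiber over a $k$-point has exactly one closed point, and a vector bundle on $\cX$ is pulled back from $Y$ as soon as the stabilizers of all closed points act trivially on its fibers \cite[Proposition 9.1 and Theorem 10.3]{Alper}.

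\noindent$\bullet$ We write $A=\A^1\setminus\{0\}$ for the punctured line when it serves as a base, and $\Gm$ when it serves as a group.

\section{Local models along a curve}

\subsection{Local models and transverse models}

\begin{deff}\label{def:model}
A \emph{local model} is a triple $(G,V,d)$ made of a connected reductive group $G$, a finite-dimensional representation $V$, and a non-zero invariant homogeneous polynomial $d\colon V\to\A^1$ of positive degree. We set $V^\circ=d^{-1}(A)$. A \emph{transverse model} for $(G,V,d)$ consists of
\begin{enumerate}
\item[(a)] a torus $\cT$ over $A$,
\item[(b)] an affine scheme $F$ over $A$ with an action of $\cT$,
\item[(c)] an isomorphism $\theta\colon[V^\circ/G]\to[F/\cT]$ of stacks over $A$.
\end{enumerate}
\end{deff}

\begin{example}[Quadruples]\label{ex:quad}
Let $k$ be any field. Let $G=\SL_2\times\Gm$ act on $V=(k^2)^4$ by
$$(g,t)\cdot(v_1,v_2,v_3,v_4)=(t\,gv_1,\;t^{-1}gv_2,\;gv_3,\;gv_4).$$
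The Pl\"ucker coordinates $p_{ij}=\det(v_i,v_j)$ satisfy
\begin{equation}\label{eq:plucker}
p_{12}p_{34}=p_{13}p_{24}-p_{14}p_{23},
\end{equation}
and $d=p_{12}+p_{34}$ is invariant. Let $F\subset\A^6$ be defined by \eqref{eq:plucker} and $p_{12}+p_{34}\neq0$. Where $p_{ij}\ne0$, a unique element of $\SL_2$ brings $(v_i,v_j)$ to $(e_1,p_{ij}e_2)$, and the two other vectors are then read off the Pl\"ucker coordinates. Hence $V^\circ\to F$ is an $\SL_2$-torsor, and $[V^\circ/G]=[F/\Gm]$. This is a transverse model with $\cT=\Gm\times A$. The torus acts with weight $1$ on $p_{13},p_{14}$, with weight $-1$ on $p_{23},p_{24}$, and trivially on $p_{12},p_{34}$.
\end{example}

\begin{example}[Cubes]\label{ex:cubes}
Let $k$ be algebraically closed of characteristic $0$. Let $G=\SL_2^3$ act on $V=k^2\otimes k^2\otimes k^2$, and let $d$ be Cayley's hyperdeterminant. This is the representation of \cite{Bhargava}. We recall a classical fact, see \cite[Ch.~14]{GKZ}: a tensor $v$ with $d(v)\neq0$ is a sum
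$$v=x_1\otimes x_2\otimes x_3+y_1\otimes y_2\otimes y_3,$$
the two summands are unique up to order, and $d(v)$ is the square of $\prod_i\det(x_i,y_i)$.

This product changes sign when the summands are exchanged. It follows that $G$ is transitive on each fiber of $V^\circ\to A$, and that the stabilizer of $v$ fixes both summands. An element of the stabilizer therefore multiplies $x_i$ by some $t_i$ and $y_i$ by $t_i^{-1}$. In this way, each ordering of the summands identifies the stabilizer with
$$T=\{(t_1,t_2,t_3)\in\Gm^3\mid t_1t_2t_3=1\}.$$
These identifications are compatible with the action of $G$, and the two orderings differ by the inversion of $T$. We embed $T$ in $G$ by the matrices $\mathrm{diag}(t_i,t_i^{-1})$. Its fixed subspace $V^T$ is spanned by $e_{111}$ and $e_{222}$, where $e_{ijl}=e_i\otimes e_j\otimes e_l$, and $d(ae_{111}+be_{222})=a^2b^2$.

For $\delta=r^2\neq 0$, put $f_\pm=e_1\pm\frac r2e_2$. The formula
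$$c(\delta)=\tfrac1r\left(f_+^{\otimes3}-f_-^{\otimes3}\right)=e_{112}+e_{121}+e_{211}+\tfrac\delta4\,e_{222}$$
defines a section $c\colon\A^1\to V$ of $d$. An invariant polynomial $h$ equals $h\circ c\circ d$ on $V^\circ$, so that $k[V]^G=k[d]$. The map $G\times A\to V^\circ$, $(g,\delta)\mapsto g\,c(\delta)$, is a morphism of smooth $A$-schemes which is smooth and surjective on each fiber, hence it is smooth and surjective. The stabilizer $\cT$ of $c|_A$ is therefore smooth over $A$, and $[V^\circ/G]\simeq[A/\cT]$. By the above description of the stabilizers, $\cT$ is the torus
\begin{equation}\label{eq:torus}
\cT=\frac{T\times\{r\neq0\}}{(t,r)\sim(t^{-1},-r)}.
\end{equation}
This is a transverse model with $F=A$.
\end{example}

\subsection{Inner and outer symmetries}

A \emph{symmetry} of a transverse model is a pair made of a group automorphism of $\cT$ and an automorphism of $F$, both over $A$ and both denoted by $\sigma$, such that $\sigma(t\cdot p)=\sigma(t)\cdot\sigma(p)$. It induces an automorphism of $[F/\cT]$. Following \cite{FL}, we call \emph{inner} the symmetries that come from the model itself, namely those given by the action of a section of $\cT$. The interesting ones are the others.

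\begin{example}\label{ex:quadsym}
For quadruples, let $\sigma$ exchange $p_{12}$ and $p_{34}$, fix the other coordinates, and be the identity on $\cT$. It preserves \eqref{eq:plucker} and $d$, and commutes with $\Gm$, so it is a symmetry of order two. It is not inner, since it exchanges the two fixed points of $\Gm$ in each fiber of $F\to A$.
\end{example}

\begin{example}\label{ex:cubesym}
For cubes, every $\sigma\in\mathrm{Aut}(T)\simeq\GL_2(\mathbb Z)$ commutes with the inversion. By \eqref{eq:torus}, it defines a symmetry, which is the identity on $F=A$.
\end{example}

\subsection{The quadratic form of a representation}

In this subsection, $k$ is algebraically closed. Let $S$ be a torus with character lattice $X^*(S)$. To a representation $\rho$ of $S$ we associate
$$Q(\rho)=\sum_\chi\chi^2\in\mathrm{Sym}^2\bigl(X^*(S)\otimes\mathbb Q\bigr),$$
the sum being over the weights of $\rho$, counted with multiplicity. This form is compatible with pull-back along morphisms of tori, and is the same for $\rho$ and its dual.

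\begin{lemma}\label{lem:positive}
Let $\rho$ be a representation of $\SL_2^n\times S'$, with $S'$ a torus, and let $x_i$ be the standard character of the diagonal torus of the $i$-th factor. On the maximal torus $\Gm^n\times S'$, we have
$$Q(\rho)=a_1x_1^2+\dots+a_nx_n^2+Q(\rho|_{S'})\qquad\text{with } a_i\geq0.$$
Moreover, $a_i=0$ if and only if the $i$-th factor acts trivially.
\end{lemma}

\begin{proof}
Write the weights as $\sum_im_ix_i+\nu$ with $\nu\in X^*(S')$. They are permuted by the sign change of each $m_i$, so the mixed terms cancel, and $a_i$ is the sum of $m_i^2$ over all weights. It vanishes if and only if the diagonal torus of the $i$-th factor acts trivially. The conjugates of this torus generate $\SL_2$.
\end{proof}

For the torus $T$ of Example \ref{ex:cubes}, let $\alpha_i$ be the restriction of $x_i$ to $T$, so that $\alpha_1+\alpha_2+\alpha_3=0$, and put
$$\Phi=\{\pm\alpha_1,\pm\alpha_2,\pm\alpha_3\}\subset X^*(T).$$
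The next lemma is the simplest case of Voronoi's reduction theory \cite{Voronoi}.

\begin{lemma}\label{lem:voronoi}
Let $\sigma\in\mathrm{Aut}(T)$, and assume that
$$\sum_{i=1}^3a_i\,\alpha_i^2=\sum_{j=1}^3b_j\,(\sigma^*\alpha_j)^2\qquad\text{with } a_i,b_j\geq0.$$
Then $b_j=0$ unless $\sigma^*\alpha_j\in\Phi$, and $a_i=0$ unless $\alpha_i\in\sigma^*\Phi$.
\end{lemma}

\begin{proof}
The quadratic form $q(x\alpha_1+y\alpha_2)=x^2-xy+y^2$ equals $1$ on $\Phi$ and is larger than $1$ on the other non-zero characters. Apply to the identity the linear forms $\chi^2\mapsto q(\chi)$ and $\chi^2\mapsto q((\sigma^*)^{-1}\chi)$. This gives
$$\sum a_i=\sum b_j\,q(\sigma^*\alpha_j)\geq\sum b_j=\sum a_i\,q\bigl((\sigma^*)^{-1}\alpha_i\bigr)\geq\sum a_i.$$
Both inequalities are therefore equalities.
\end{proof}

\section{Vector bundles I: The Theorem}

In this section, we are given a local model $(G,V,d)$, a transverse model $(\cT,F,\theta)$, and a symmetry $\sigma$ with $\sigma^2=\mathrm{id}$. We first build a stack whose outer holonomy is $\sigma$, and then study its vector bundles.

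We start with the Galois cover. Consider
$$C=\{\delta\in\A^1\mid1+4\delta\neq0\},\qquad\tilde C=\{u\in\A^1\mid1+2u\neq0\}.$$
In every characteristic, $\delta=u^2+u$ defines an \'etale double cover $\tilde C\to C$, with deck transformation $\iota(u)=-1-u$. The points over $\delta=0$ are $u=0$ and $u=-1$. We set
$$L=C\setminus\{0\},\qquad\tilde L=\tilde C\setminus\{0,-1\},\qquad U=\tilde C\setminus\{-1\}.$$
Thus $\tilde L\to L$ is a Galois cover, while $U\to C$ is \'etale and surjective, with a single point over $0$. The cover stays connected after the base changes that we need:

\begin{lemma}\label{lem:irred}
If $h$ is a non-zero homogeneous polynomial of positive degree, in variables other than $u$, then $u^2+u-h$ is irreducible over every extension of $k$.
\end{lemma}

\begin{proof}
Otherwise $h=f^2+f$ for a non-constant polynomial $f$. Replacing $f$ by $-1-f$ if necessary, we may assume $f(0)=0$. Then $f^2+f$ has a non-zero term of degree at most $\deg f$ and one of degree $2\deg f$, so it is not homogeneous.
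\end{proof}

\subsection{Reconstruction}\label{sec:rec}

Let
$$M=V\times_{\A^1}U=\{(v,u)\in V\times U\mid d(v)=u^2+u\},\qquad M^\circ=V\times_{\A^1}\tilde L,$$
and let $o=(0,0)\in M$. The scheme $M$ is affine and \'etale over $V$, hence smooth. It is geometrically irreducible by Lemma \ref{lem:irred}. The group $G$ acts on $M$, fixes $o$, and preserves the affine open subset $M^\circ$.

\medskip
\textbf{Step 1: The stack over $L$.}
Consider
$$F_\sigma=\frac{F\times_A\tilde L}{(\sigma,\iota)},\qquad\cT_\sigma=\frac{\cT\times_A\tilde L}{(\sigma,\iota)},\qquad\cX^\circ=[F_\sigma/\cT_\sigma].$$
By Galois descent, $F_\sigma$ is an affine scheme over $L$ and $\cT_\sigma$ is a torus over $L$ acting on it. In particular, $\cX^\circ$ has affine diagonal. Using $\theta$, we have
\begin{equation}\label{eq:pullback}
\cX^\circ\times_L\tilde L=[F/\cT]\times_A\tilde L\simeq[M^\circ/G].
\end{equation}
By construction, the projection $\pi\colon[F/\cT]\times_A\tilde L\to\cX^\circ$ comes with isomorphisms
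\begin{equation}\label{eq:holonomy}
\pi(\xi,u)\simeq\pi(\sigma\xi,\iota u)
\end{equation}
which are functorial in $\xi$.

\medskip
\textbf{Step 2: The groupoid.}
By \eqref{eq:pullback}, the morphism $M^\circ\to\cX^\circ$ is smooth and surjective. Let $R^\circ=M^\circ\times_{\cX^\circ}M^\circ$ be the corresponding smooth groupoid over $M^\circ$. It is an affine scheme, since $M^\circ$ and the diagonal of $\cX^\circ$ are affine.

The values of $u$ at the source and at the target define a map from $R^\circ$ to $\tilde L\times_L\tilde L$, which is the disjoint union of the diagonal and of the graph of $\iota$. By \eqref{eq:pullback}, the part of $R^\circ$ over the diagonal is the action groupoid $G\times M^\circ$. Denote the other part by $R_-$, and set
$$R=(G\times M)\sqcup R_-.$$
This is an affine scheme. It is the union of the open subsets $G\times M$ and $R^\circ$, whose groupoid structures agree on the intersection $G\times M^\circ$. Since $M^\circ$ is $G$-invariant, a string of composable arrows that involves $R_-$ has all its objects in $M^\circ$. Every such string therefore lies in $R^\circ$, and every other string lies in $G\times M$. It follows that the structure maps glue and satisfy the groupoid axioms. The source and target of $R\rightrightarrows M$ are smooth.

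\begin{deff}\label{def:rec}
We call $\cX_\sigma=[M/R]$ the stack \emph{reconstructed} from the local model and the outer holonomy $\sigma$. The image of $o$ in $\cX_\sigma$ is again denoted by $o$.
\end{deff}

\begin{prop}\label{prop:rec}
The stack $\cX_\sigma$ has the following properties.
\begin{enumerate}
\item It is algebraic, smooth, geometrically irreducible, and has affine diagonal. Its dimension is $\dim V-\dim G$.
\item The function $d$ induces a morphism $\cX_\sigma\to C$, with $\cX_\sigma\times_CL=\cX^\circ$ and $\cX_\sigma\times_CU=[M/G]$.
\item The point $o$ defines a closed substack $\B G\subset\cX_\sigma$, with normal bundle $V$.
\item In characteristic $0$, it has an affine good moduli space, whose base change to $U$ is $\operatorname{Spec}k[V]^G\times_{\A^1}U$.
\end{enumerate}
\end{prop}

\begin{proof}
Item (1) holds because $M$ is smooth and geometrically irreducible, $R\to M$ is smooth of relative dimension $\dim G$, and $R\to M\times M$ is a morphism of affine schemes.

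The function $d$ is $R$-invariant, and the restriction of $R$ to $M^\circ$ is $R^\circ$. This gives the first equality in (2). The morphism $M\to\cX_\sigma\times_CU$ is smooth, since $U\to C$ is \'etale. It is surjective over $\tilde L$ by \eqref{eq:pullback}, and over $u=0$ because $U$ has a single point over $0$. The associated groupoid is made of the arrows of $R$ that preserve $u$, that is, it is $G\times M$. This gives the second equality.

No arrow of $R_-$ starts at $o$, so $\{o\}$ is a closed orbit of $R$ with stabilizer $G$. Its normal space is $T_oM=V$, which proves (3).

In characteristic $0$, the group $G$ is linearly reductive, so push-forward along $[M/G]\to U$ is exact. By (2) and faithfully flat base change, so is push-forward along $\cX_\sigma\to C$. Since $C$ is affine, $\cX_\sigma\to\operatorname{Spec}\Gamma(\cX_\sigma,\cO)$ is a good moduli space. Flat base change gives the last assertion.
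\end{proof}

\begin{rem}
The stack $\cX_\sigma$ is the pushout of the open immersion $[M^\circ/G]\subset[M/G]$ and of the \'etale morphism $[M^\circ/G]\to\cX^\circ$. Such pushouts are constructed in general by Rydh \cite{Rydh}. We have written out the groupoid because it makes the affineness of the diagonal visible.
\end{rem}

\subsection{From outer holonomy to weights}

In this subsection, $k$ is algebraically closed. For a morphism $\lambda\colon S\to G$ from a torus, we denote by $V^\lambda$ the fixed subspace. If $v\in V^\lambda\cap V^\circ$, then $\lambda$ makes $S$ act by automorphisms on the object $\theta(v)$ of $[F/\cT]$, and hence on the object $\sigma\theta(v)$.

\begin{deff}\label{def:related}
Two morphisms $\lambda_1,\lambda_2\colon S\to G$ are \emph{related by $\sigma$} if
\begin{enumerate}
\item[(a)] $d$ vanishes identically neither on $V^{\lambda_1}$ nor on $V^{\lambda_2}$, and
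\item[(b)] whenever $v'\in V^{\lambda_1}$ and $v''\in V^{\lambda_2}$ satisfy $d(v')=d(v'')\neq0$, there is an isomorphism $\sigma\theta(v')\simeq\theta(v'')$ that intertwines the two actions of $S$, possibly up to the inversion of $S$.
\end{enumerate}
\end{deff}

\begin{prop}\label{prop:constraint}
Let $E$ be a vector bundle on an open substack $\cW\subset\cX_\sigma$ containing $o$, and let $E_o$ be its fiber at $o$, seen as a representation of $G$. If $\lambda_1$ and $\lambda_2$ are related by $\sigma$, then
$$Q(\lambda_1^*E_o)=Q(\lambda_2^*E_o).$$
\end{prop}

\begin{proof}
Let $W\subset M$ be the inverse image of $\cW$. The pull-back of $E$ to $W$ is a $G$-equivariant vector bundle. For $i=1,2$, put
$$W_i=W\cap\bigl(V^{\lambda_i}\times_{\A^1}U\bigr).$$
It contains $o$, and is irreducible by (a) and Lemma \ref{lem:irred}. Through $\lambda_i$, the torus $S$ acts trivially on $W_i$, so that $E|_{W_i}$ is a direct sum of weight subbundles, each of constant rank. Hence the representation of $S$ on the fiber of $E$ at any point of $W_i$ is isomorphic to $\lambda_i^*E_o$.

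By (a), the function $u$ is not constant on $W_i$, so it takes all but finitely many values. We can therefore choose $u\in\tilde L$, and points $(v',u)\in W_1$ and $(v'',\iota u)\in W_2$. Since $d(v')=d(v'')\neq0$, Equation \eqref{eq:holonomy} and (b) give isomorphisms in $\cX^\circ$
$$\pi\bigl(\theta(v'),u\bigr)\simeq\pi\bigl(\sigma\theta(v'),\iota u\bigr)\simeq\pi\bigl(\theta(v''),\iota u\bigr),$$
whose composition intertwines the actions of $S$ up to inversion. Comparing the fibers of $E$, we find that $\lambda_1^*E_o$ is isomorphic to $\lambda_2^*E_o$ or to its dual.
\end{proof}

\subsection{Conclusion}

We can now answer Question \ref{q:main}, together with \textbf{Q2} and \textbf{Q3a}.

\begin{theorem}\label{thm:main}
Let $k$ be any field, and let $\cX$ be the stack reconstructed from the quadruples of Example \ref{ex:quad} and the symmetry of Example \ref{ex:quadsym}. Then $\cX$ is smooth, of finite type, geometrically irreducible of dimension $4$, has affine diagonal, and contains a dense open subscheme. In characteristic $0$, it has an affine good moduli space. For every open substack $\cW$ containing $o$:
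\begin{enumerate}
\item[(i)] the subgroup $\SL_2$ of the stabilizer of $o$ acts trivially on the fiber at $o$ of every vector bundle on $\cW$,
\item[(ii)] $\cW$ does not have the resolution property,
\item[(iii)] $\cW$ is not a quotient stack.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertions are those of Proposition \ref{prop:rec}, except for the open subscheme. The open subset $\{p_{13}\neq0\}$ of $F$ is $\sigma$-invariant, and is the product of $\Gm$ with the $\sigma$-invariant slice $\{p_{13}=1\}$. The twist of this slice is an affine scheme which is open in $\cX^\circ$. It is non-empty, hence dense in $\cX$.

The construction commutes with extensions of the base field, so to prove (i) we may assume that $k$ is algebraically closed. Consider the two morphisms from $\Gm$ to $G$ given by
$$\lambda_1(t)=\bigl(\mathrm{diag}(t^{-1},t),\,t\bigr),\qquad\lambda_2(t)=(1,t).$$
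Their fixed subspaces are
$$V^{\lambda_1}=\{(ae_1,be_2,0,0)\},\qquad V^{\lambda_2}=\{(0,0,v_3,v_4)\}.$$
On the first one, the only non-zero Pl\"ucker coordinate is $p_{12}=ab$. On the second one, it is $p_{34}=\det(v_3,v_4)$. Condition (a) of Definition \ref{def:related} therefore holds. Moreover, if $v'$ and $v''$ are as in condition (b), then $\sigma$ maps the image of $v'$ in $F$ to the image of $v''$. The stabilizer of this point of $[F/\Gm]$ is $\Gm$, and both $\lambda_1$ and $\lambda_2$ project to the identity of $\Gm$. Hence $\lambda_1$ and $\lambda_2$ are related by $\sigma$.

Let $E$ be a vector bundle on $\cW$. By Lemma \ref{lem:positive}, we have $Q(E_o)=a_1x_1^2+a'\tau^2$, with $\tau$ the standard character of $\Gm$. Therefore
$$Q(\lambda_1^*E_o)=(a_1+a')\,\tau^2,\qquad Q(\lambda_2^*E_o)=a'\,\tau^2.$$
Proposition \ref{prop:constraint} gives $a_1=0$, which is (i) by Lemma \ref{lem:positive}.

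The standard representation of $\SL_2$ defines a coherent sheaf on the closed substack $\B G$, hence on $\cW$. If this sheaf were a quotient of a vector bundle $E$, the standard representation would be a quotient of $E_o$, contrary to (i). This proves (ii). Last, (i) shows that $G$ acts faithfully on no fiber $E_o$, which proves (iii).
\end{proof}

\begin{cor}\label{cor:K}
For $\cW$ as in Theorem \ref{thm:main}, the classes of vector bundles do not generate the Grothendieck group $G_0(\cW)$ of coherent sheaves.
\end{cor}

\begin{proof}
Since $\cW$ is smooth, derived restriction to $\B G$ defines a morphism from $G_0(\cW)$ to the representation ring of $G$. By (i), it maps every vector bundle to a character which does not depend on the variable in $\SL_2$. It maps the structure sheaf of $\B G$ to $\sum_j(-1)^j\Lambda^jV^*$, whose character is $\prod_\chi(1-\chi^{-1})$, the product being over the weights of $V$. This character is not zero, since no weight is trivial, and it vanishes on $\{1\}\times\Gm$. Hence it does depend on the variable in $\SL_2$.
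\end{proof}

\begin{rem}
Smoothness ensures that a vector bundle on an open substack extends to a class in $G_0$, that is, to a virtual representation at $o$. For a virtual representation, the coefficient $a_1$ may have either sign, and its vanishing says little. The proof rests on the fact that an actual representation has $a_1\geq0$, with equality only in the trivial case.
\end{rem}

\section{Vector bundles II: Particular Cases}

From now on, $k$ is algebraically closed of characteristic $0$.

\subsection{The case of cubes}

For cubes there are infinitely many possible outer holonomies, and we can decide Question \ref{q:main} for each of them.

\begin{theorem}\label{thm:cubes}
Let $\sigma\in\mathrm{Aut}(T)$ satisfy $\sigma^2=\mathrm{id}$, and let $\cX_\sigma$ be reconstructed from the cubes of Example \ref{ex:cubes}. Then $\cX_\sigma\to C$ is a good moduli space, and the following are equivalent:
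\begin{enumerate}
\item[(i)] $\cX_\sigma$ has the resolution property,
\item[(ii)] some open neighborhood of $o$ is a quotient stack,
\item[(iii)] $\sigma^*\Phi=\Phi$.
\end{enumerate}
If $\sigma^*\Phi\cap\Phi=\emptyset$, then every vector bundle on $\cX_\sigma$ is trivial.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{prop:rec}, since $k[V]^G=k[d]$.

Let $\lambda_1\colon T\to G$ be the inclusion, and let $\lambda_2=\lambda_1\circ\sigma$. Both have $V^T$ as fixed subspace, and $d$ is not zero on it. For $v\in V^T$ with $d(v)=\delta\neq0$, the isomorphism from $T$ to the fiber $\cT_\delta$ induced by $\theta$ is one of the two given by \eqref{eq:torus}, which differ by the inversion. Since all objects of $\B\cT_\delta$ over $k$ are isomorphic, $\lambda_1$ and $\lambda_2$ are related by $\sigma$. For a vector bundle $E$ defined near $o$, Lemma \ref{lem:positive} and Proposition \ref{prop:constraint} give
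$$\sum a_i\,\alpha_i^2=\sum a_i\,(\sigma^*\alpha_i)^2.$$
By Lemma \ref{lem:voronoi}, we conclude that
\begin{equation}\label{eq:trivial}
\text{the $i$-th factor of $G$ acts trivially on $E_o$ unless }\sigma^*\alpha_i\in\Phi.
\end{equation}

Let $N=k^2\oplus k^2\oplus k^2$ be the sum of the three standard representations of $G$. Under (i), there is a vector bundle whose fiber at $o$ surjects onto $N$. Under (ii), there is one near $o$ whose fiber at $o$ is faithful. In both cases, \eqref{eq:trivial} implies (iii).

Conversely, assume (iii). Restricting $N$ along the section $c$ gives a representation of $\cT$. Over the double cover $\delta=r^2$, it has a basis of weight vectors $(f_\chi)_{\chi\in\Phi}$, where $f_{\pm\alpha_i}$ is the vector $f_\pm$ of the $i$-th summand. The deck transformation $r\mapsto-r$ exchanges $f_\chi$ and $f_{-\chi}$, so it commutes with the involution $f_\chi\mapsto f_{\sigma^*\chi}$. This involution therefore descends to $A$, and it intertwines the action of $t\in\cT$ with that of $\sigma(t)$. Twisting by it gives a representation of $\cT_\sigma$, that is, a vector bundle on $\cX^\circ$, whose pull-back to $[M^\circ/G]$ is the one defined by $N$. The actions of $R^\circ$ on $M^\circ\times N$ and of $G$ on $M\times N$ then glue to an action of $R$, which defines a vector bundle of rank $6$ on $\cX_\sigma$.

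Let $P$ be its frame bundle. We have $P\times_CU=[(M\times\GL_6)/G]$. This is an affine scheme, because $G$ is a reductive closed subgroup of $\GL_6$. By descent along $U\to C$, the stack $P$ is an affine scheme. Hence $\cX_\sigma=[P/\GL_6]$, which gives (ii), and also (i) by \cite{Thomason}.

Last, assume $\sigma^*\Phi\cap\Phi=\emptyset$, and let $E$ be a vector bundle on $\cX_\sigma$. By \eqref{eq:trivial}, $G$ acts trivially on $E_o$. Hence $T$ acts trivially on the fibers of $E$ along the connected scheme $V^T\times_{\A^1}U$. The closed points of $\cX_\sigma$ are $o$ and the points over $L$. The latter are images of points of this scheme with stabilizer $T$. So $E$ is pulled back from $C$, which is open in $\A^1$, and $E$ is trivial.
\end{proof}

\begin{example}\label{ex:far}
The formulas
$$\sigma^*\alpha_1=2\alpha_1-3\alpha_2,\qquad\sigma^*\alpha_2=\alpha_1-2\alpha_2$$
define an involution, with $\sigma^*\alpha_3=-3\alpha_1+5\alpha_2$. It satisfies $\sigma^*\Phi\cap\Phi=\emptyset$. All vector bundles on $\cX_\sigma$ are then trivial, although all its stabilizers have dimension at least $2$.
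\end{example}

\subsection{A projective moduli space}

An outer symmetry can also be used as a transition function between two Zariski charts. Let $\sigma\in\mathrm{Aut}(T)$ be arbitrary. By \eqref{eq:torus}, the map $(t,r)\mapsto(\sigma(t),1/r)$ induces an automorphism of $[A/\cT]\simeq[V^\circ/G]$ over $\delta\mapsto1/\delta$. Gluing two copies of the stack of cubes $[V/G]$ by this automorphism, we obtain a stack $\cP_\sigma$ over $\mathbb P^1$.

\begin{prop}\label{prop:P1}
The stack $\cP_\sigma$ is smooth, has affine diagonal, and has $\mathbb P^1$ as good moduli space. It has the resolution property over each of the two standard charts of $\mathbb P^1$. If $\sigma^*\Phi\cap\Phi=\emptyset$, then all its vector bundles are pulled back from $\mathbb P^1$, so that it does not have the resolution property.
\end{prop}

\begin{proof}
Over each chart, $\cP_\sigma\to\mathbb P^1$ is the morphism $[V/G]\to\A^1$. Since $\mathbb P^1$ is separated, this proves the first two sentences.

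Let $E$ be a vector bundle, and let $E_0,E_\infty$ be its fibers at the origins of the two charts. Since $V^T$ is connected, the representation of the stabilizer of a point over $A$ on the fiber of $E$ is $E_0|_T$ when computed in the first chart, and $E_\infty|_T$ when computed in the second one. The two identifications of this stabilizer with $T$ differ by $\sigma$, up to inversion. Hence $Q(E_0|_T)=\sigma^*Q(E_\infty|_T)$. By Lemmas \ref{lem:positive} and \ref{lem:voronoi}, $G$ acts trivially on $E_0$ and $E_\infty$. The stabilizers of all closed points then act trivially, and $E$ is pulled back from $\mathbb P^1$. As in Theorem \ref{thm:main}, a non-trivial representation of $G$ placed at an origin is not a quotient of a vector bundle.
\end{proof}

Together with Example \ref{ex:far}, this answers \textbf{Q3b}.

\subsection{The five-dimensional node}

Let $k=\mathbb C$. We return to quadruples, but we drop the factor $\Gm$. That is, we take $G=\SL_2$ and the trivial torus $\cT$, with $V$, $d$, $F$ and $\sigma$ as in Examples \ref{ex:quad} and \ref{ex:quadsym}. There are then no stabilizers over $L$, and Proposition \ref{prop:constraint} gives no information. We use instead the action of the outer holonomy on the homology of the fibers.

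\begin{prop}\label{prop:node}
The reconstructed stack $\cX'$ is smooth of dimension $5$ with affine diagonal. Its good moduli space $Y$ is an affine variety whose only singularity is an ordinary double point, and $\cX'\to Y$ is an isomorphism away from this point. Assertions {\rm(i)--(iii)} of Theorem \ref{thm:main} hold for $\cX'$.
\end{prop}

\begin{proof}
The quotient $\operatorname{Spec}\mathbb C[V]^{\SL_2}$ is the quadric cone \eqref{eq:plucker}, and $[V/\SL_2]$ is isomorphic to it away from the vertex. Proposition \ref{prop:rec} therefore gives the first two sentences. As before, it remains to prove (i). Let $E$ be a vector bundle on an open neighborhood $\cW$ of $o$, with $Q(E_o)=a_1x_1^2$, and let $W\subset M$ be the inverse image of $\cW$.

The map $j(z_1,z_2)=(-\bar z_2,\bar z_1)$ commutes with $\SU(2)$ and satisfies $\det(v,jv)=|v|^2$. For $\varepsilon>0$, consider the $\SU(2)$-invariant ball
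$$D=\bigl\{(v_1,jv_1,v_3,jv_3)\;\big|\;|v_1|^2+|v_3|^2\leq\varepsilon\bigr\}\subset V.$$
The function $d$ equals $\varepsilon$ on its boundary. The Pl\"ucker coordinates identify $\partial D/\SU(2)$ with the $4$-sphere $\Sigma\subset F$ on which $p_{12},p_{34}$ are real with sum $\varepsilon$, $p_{24}=\bar p_{13}$, $p_{23}=-\bar p_{14}$, and
$$(p_{12}-p_{34})^2+4|p_{13}|^2+4|p_{14}|^2=\varepsilon^2.$$
The map $\partial D\to\Sigma$ is the Hopf fibration $S^7\to S^4$. The symmetry $\sigma$ preserves $\Sigma$ and acts on it by a reflection.

For small $\varepsilon$, the small root $u$ of $u^2+u=d(v)$ lifts $D$ equivariantly to $W$. Let $u_0$ be its value on $\partial D$, and define
$$f\colon\Sigma\longrightarrow\cW\cap F_\sigma,\qquad f(p)=[p,u_0].$$
Since $D$ contracts equivariantly onto $o$, the pull-back of $E$ to $D$ is isomorphic to $D\times E_o$ as a topological $\SU(2)$-equivariant bundle. Hence $f^*E$ is associated with the Hopf fibration through the representation $E_o$, and
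\begin{equation}\label{eq:c2}
\bigl\langle c_2(f^*E),[\Sigma]\bigr\rangle=\pm\,a_1/2.
\end{equation}

Now choose a path $(u_s)_{0\leq s\leq1}$ in $\tilde L$ from $u_0$ to $\iota u_0$. The maps
$$f_s(p)=\Bigl[\frac{u_s^2+u_s}{\varepsilon}\,p,\;u_s\Bigr]$$
form a homotopy in $F_\sigma$ from $f$ to $f\circ\sigma$. Since $\sigma$ reverses the orientation of $\Sigma$, we get $2f_*[\Sigma]=0$ in $H_4(F_\sigma,\mathbb Z)$. On the other hand, $E|_{\cW\cap F_\sigma}$ extends to a coherent sheaf on the smooth affine variety $F_\sigma$, and this sheaf has a finite locally free resolution. So $c_2(f^*E)$ is the pull-back of a class in $H^4(F_\sigma,\mathbb Z)$. The integer \eqref{eq:c2} therefore vanishes, and Lemma \ref{lem:positive} gives (i).
\end{proof}

\begin{rem}
The morphism $\cX'\to Y$ is a quaternionic analogue of Atiyah's small resolution of a three-dimensional node \cite{Atiyah}. It is classical that the latter may fail to be a scheme when the two rulings at the node are exchanged globally, since the first Chern class of every vector bundle then vanishes on the exceptional curve. This leaves room for bundles of type $\cO(1)\oplus\cO(-1)$. In dimension five, the class that has to vanish is the second Chern class of a representation of $\SL_2$, and no such cancellation is possible.
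\end{rem}

\begin{thebibliography}{99}

\bibitem{Alper}
J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

\bibitem{AHR1}
J.~Alper, J.~Hall, and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. (2) \textbf{191} (2020), 675--738.

\bibitem{AHR2}
J.~Alper, J.~Hall, and D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, arXiv:1912.06162.

\bibitem{Atiyah}
M.~F. Atiyah, \emph{On analytic surfaces with double points}, Proc. Roy. Soc. London Ser. A \textbf{247} (1958), 237--244.

\bibitem{Bhargava}
M.~Bhargava, \emph{Higher composition laws I: A new view on Gauss composition, and quadratic generalizations}, Ann. of Math. (2) \textbf{159} (2004), 217--250.

\bibitem{SGA3}
M.~Demazure and A.~Grothendieck (eds.), \emph{Sch\'emas en groupes II (SGA 3)}, Lecture Notes in Mathematics, vol. 152, Springer, 1970.

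\bibitem{EHKV}
D.~Edidin, B.~Hassett, A.~Kresch, and A.~Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

\bibitem{FL}
S.-R. Fischer and C.~Laurent-Gengoux, \emph{A classification of neighborhoods around leaves of a singular foliation}, arXiv:2401.05966.

\bibitem{GKZ}
I.~M. Gelfand, M.~M. Kapranov, and A.~V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{Gross}
P.~Gross, \emph{Tensor generators on schemes and stacks}, Algebr. Geom. \textbf{4} (2017), 501--522.

\bibitem{Kresch}
A.~Kresch, \emph{Flattening stratification and the stack of partial stabilizations of prestable curves}, Bull. Lond. Math. Soc. \textbf{45} (2013), 93--102.

\bibitem{KV}
A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

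\bibitem{Rydh}
D.~Rydh, \emph{\'Etale d\'evissage, descent and pushouts of stacks}, J. Algebra \textbf{331} (2011), 194--223.

\bibitem{Thomason}
R.~W. Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. \textbf{65} (1987), 16--34.

\bibitem{Totaro}
B.~Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. \textbf{577} (2004), 1--22.

\bibitem{Voronoi}
G.~Voronoi, \emph{Nouvelles applications des param\`etres continus \`a la th\'eorie des formes quadratiques. Premier m\'emoire}, J. Reine Angew. Math. \textbf{133} (1908), 97--178.

\end{thebibliography}

\end{document}
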